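\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Limit shape and Gaussian fluctuations\\ for the oil and water model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjectured scaling limit of the oil and water model on $\Z^d$, for every $d$, and show that its odometer has Gaussian fluctuations when $d\le3$.
On $\Z$ these have the predicted order $n^{7/6}$, and the rightmost particle has Gaussian fluctuations of order $n^{1/6}$ around $(18\pi n)^{1/3}$.
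\end{abstract}

\section{Introduction}

Oil and water is a system of two species of particles on $\Z^d$.
A site holding both species may \emph{fire}: it sends one oil particle and one water particle to neighbors chosen uniformly and independently.
A site holding a single species does nothing.
We put $n$ particles of each species at the origin and fire until the species are separated.
The \emph{odometer} $u_n(x)$ is the number of times $x$ fires.

The model was introduced by Candellero, Ganguly, Hoffman and Levine~\cite{CGHL} as a two-type Abelian network~\cite{BL}.
In internal DLA~\cite{LBG} or activated random walks, a site retains at most one particle.
Here it retains the difference of two large counts, so the growth is governed by noise.
For $d=1$ it was proved in~\cite{CGHL} that $\max u_n$ has order $n^{4/3}$, and that most particles stop within distance $n^{1/3+\eps}$.
Fixation at every density on vertex-transitive graphs was proved in~\cite{CST}.

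Four problems were left open in~\cite{CGHL}.
The authors conjectured that the rescaled odometer on $\Z$ has a deterministic limit, which they computed assuming its existence.
They conjectured a rotationally symmetric limit on $\Z^d$, at the length scale $n^{1/(d+2)}$.
They predicted that the odometer on $\Z$ has standard deviation of order $n^{7/6}$.
Finally, they asked whether the position of the rightmost particle, divided by $n^{1/3}$, is tight, and whether it tends to a constant.
We know of no later progress on these problems, and we settle all four.

Let $R=n^{1/(d+2)}$ and $\kappa=\sqrt{(2d-1)/(2\pi d)}$.
The limit is the compactly supported radial solution of
\begin{equation}\label{eq:pde}
-\tfrac1{2d}\Delta w+\kappa\sqrt w=\delta_0
\end{equation}
constructed in Lemma~\ref{lem:profile}.
It is positive exactly on an open ball, whose radius we call $r$.
For $d=1$ we have $r=(18\pi)^{1/3}$ and $w(z)=(r-|z|)_+^4/(72\pi)$.
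Write $W(x)=R^4w(x/R)$.

\begin{theorem}\label{thm:shape}
Let $d\ge1$, $\theta=\min(d,4)/2$, and $\eps,c,k>0$.
For large $n$, with probability at least $1-n^{-k}$,
\[
|u_n(x)-W(x)|\le R^{4-\theta+\eps}\quad\text{for all }|x|\ge cR\quad(\text{for all $x$ if }d=1),
\]
and
\[
\{|x|\le rR-R^{1-\theta/4+\eps}\}\subseteq\{u_n>0\}\subseteq\{|x|\le rR+R^{1-\theta/4+\eps}\}.
\]
\end{theorem}

By Borel--Cantelli, $R^{-4}u_n(\lfloor Rz\rfloor)\to w(z)$ almost surely for all $z\ne0$.

Our main result identifies the fluctuations.
Let $\cK$ be the Green function of $-\frac1{2d}\Delta+\frac{\kappa}{2\sqrt w}$ in the ball of radius $r$, with Dirichlet boundary condition.
Put $\chi(t)=\frac2\pi(\sqrt{1-t^2}+t\arcsin t-1)$, $\varrho=\frac1{2d(2d-1)}$ and
\[
\sigma_d^2=\frac{2d-1}{4d}\Big(\chi(1)+2d\,\chi(\varrho)+2d(d-1)\chi(2\varrho)\Big).
\]

\begin{theorem}\label{thm:clt}
Let $d\le3$.
Fix finitely many points $z_i$ with $|z_i|<r$, nonzero if $d\ge2$, and let $x_i=\lfloor Rz_i\rfloor$.
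The vector with entries $R^{-(4-d/2)}(u_n(x_i)-W(x_i))$ converges in law, and with its first two moments, to a centered Gaussian vector with covariances
\[
\sigma_d^2\int\cK(z_i,y)\,\cK(z_j,y)\,w(y)\dd y .
\]
\end{theorem}

For $d=1$ the normalization is $n^{7/6}$, and $\sigma_1^2=\frac13-\frac{3-\sqrt3}{2\pi}$.
For instance, $\operatorname{Var}u_n(0)\sim\frac1{198}\sigma_1^2r^4n^{7/3}$.

\begin{theorem}\label{thm:edge}
Let $d=1$ and let $\rho_n$ be the final position of the rightmost particle.
Then $n^{-1/6}(\rho_n-(18\pi n)^{1/3})$ converges in law to a centered Gaussian variable with variance $\frac4{99}\sigma_1^2r^4$.
\end{theorem}

We do not identify the fluctuations of the odometer for $d\ge4$, where the variance integral diverges, nor those of the boundary for $d\ge2$.

The proof of Theorem~\ref{thm:clt} uses a scheme devised for activated random walks by Basu, Ganguly and Hoffman~\cite{BGH}, which we take from Asselah, Rolla and Schapira~\cite{ARS}.
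Space is cut into blocks, each described by one integer, its coarse-grained odometer.
These integers are linked by the mass balance equations and depend on all the randomness.
One does not compute them, but sums an exponential moment over their possible values.
In~\cite{BGH,ARS} this yields an upper bound on a density.

We need a two-sided estimate that is accurate at the scale of the fluctuations, and the new point is the choice of the quantity to be summed.
We apply the scheme only to the mass created when the oil--water imbalance changes sign during a short final window of firings.
The rest is a sum of locally dependent variables plus small martingales.
The single-block estimate is proved in \S\ref{sec:block}, and Theorems~\ref{thm:clt} and~\ref{thm:edge} in \S\ref{sec:clt} and \S\ref{sec:edge}.
Testing the mass balance against a Green function is in the spirit of~\cite{LBG,JLS}.

Finally, in \S\ref{sec:shape} we prove Theorem~\ref{thm:shape} by martingale arguments.
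That section relies only on \S\ref{sec:def}.

\section{Definitions and main tools}\label{sec:def}

We write $X\lesssim Y$ for $X\le CY$, and $\jp x=\max(1,|x|)$.
An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $k$, it fails with probability $O(n^{-k})$.
This is always uniform in the parameters, so polynomially many such events can be intersected.
As in~\cite{EKY}, we write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le n^{\eps'}Y$ w.o.p.\ for every $\eps'>0$.
Let $Pv(x)$ be the average of $v$ over the neighbors of $x$, let $Lv=v-Pv$, and let $G_U$ be the Green function of $L$ in a finite set $U$.

\subsubsection*{Site-wise representation and the Abelian property}

Each site carries an independent stack of i.i.d.\ instructions, each of which gives the destinations of the two particles in one firing.
An \emph{odometer} is a finitely supported function $v:\Z^d\to\{0,1,\dots\}$.
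Let $I^o_x(v)$ and $I^w_x(v)$ count the oil and water particles sent to $x$ when each site $y$ uses its first $v(y)$ instructions.
Put
\[
D_x(v)=I^o_x(v)-I^w_x(v),\qquad N_x(v)=\tfrac12\big(I^o_x(v)+I^w_x(v)\big)-Pv(x).
\]
The number of \emph{pairs} at $x$, that is, the smaller of its two particle counts, is then
\begin{equation}\label{eq:pairs}
p_x(v)=n\delta_0(x)-Lv(x)+N_x(v)-\tfrac12|D_x(v)|.
\end{equation}
Firing $x$ is \emph{legal} if $p_x\ge1$.
We also allow illegal firings, and negative counts.

An odometer $v$ supported in $U$ \emph{stabilizes} $U$ if $p_x(v)\le0$ on $U$.
If moreover $v'\le v$ and $v'(x)=v(x)$ at some $x\in U$, then $p_x(v')\le p_x(v)\le0$.
So legal firings in $U$ which start below $v$ stay below $v$.
Hence, in whatever order we fire legally in $U$, we end at the least stabilizing odometer $u_U$.
This is the Abelian property, and it holds for any finite initial configuration.
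We have $u_n=u_{\Z^d}$.
Since $p_x(u_U)=0$ on $U$, we get the \emph{mass balance equations}
\begin{equation}\label{eq:balance}
Lu_U=n\delta_0+N(u_U)-\tfrac12|D(u_U)|\quad\text{on }U.
\end{equation}

\subsubsection*{Explorations and martingales}

An \emph{exploration} is a sequence of firings in which the next site, and the decision to stop, depend only on the instructions already used.
The unused instructions remain i.i.d.
So, if $v_t$ is the odometer after $t$ steps,
\begin{equation}\label{eq:mart}
N_x(v_t),\qquad D_x(v_t),\qquad D_x(v_t)^2-\tfrac{2d-1}{d}Pv_t(x)
\end{equation}
are martingales.
In a legal exploration the sum of the squared imbalances is at most $4n^2$, and its mean grows by at least $1$ per firing.
So the expected number of firings is at most $4n^2$, from any configuration with $n$ particles of each species.
By the Markov property,
\begin{equation}\label{eq:total}
\Pb\big(\textstyle\sum_xu_n(x)>8n^2k\big)\le2^{-k},\qquad k=1,2,\dots
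\end{equation}

Suppose an exploration fires each $y$ at most $k(y)$ times, and a martingale $M$ changes by at most $c(y)$ when $y$ fires, with $k$ and $c$ deterministic.
Azuma's inequality gives
\begin{equation}\label{eq:azuma}
\sup_t|M_t-M_0|\prec\Big(\sum_yk(y)c(y)^2\Big)^{1/2}.
\end{equation}
We also apply Hoeffding's inequality to every stretch of the first $n^2$ instructions of a stack.
This shows that, simultaneously for all odometers $v,v'\le n^2$,
\begin{equation}\label{eq:modulus}
\big|I^\bullet_x(v)-I^\bullet_x(v')-P(v-v')(x)\big|\prec\max_{y\sim x}|v(y)-v'(y)|^{1/2},\qquad \bullet\in\{o,w\}.
\end{equation}
The same bound holds for the increments of $D_x$ and $N_x$, and for the centered count along a single directed edge.

For deterministic $v$, $D_x(v)$ is a sum of $2dPv(x)$ bounded centered i.i.d.\ variables.
The Berry--Esseen bounds, in $L^1$ and in $L^\infty$, give
\begin{equation}\label{eq:mean}
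\begin{gathered}
m_x(v):=\tfrac12\E|D_x(v)|=\kappa\sqrt{Pv(x)}+O(1),\\
\Pb(|D_x(v)|\le J)\lesssim J/\sqrt{Pv(x)}\qquad(J\ge1).
\end{gathered}
\end{equation}

Let $v_-\le v_+$ be deterministic odometers supported in $U$.
The \emph{restarted exploration} first fires each $y$ exactly $v_-(y)$ times, legally or not.
It then fires legally as long as possible without exceeding $v_+$.
\emph{If $v_-\le u_U\le v_+$, it ends at $u_U$.}
Indeed, its final odometer $v$ is at most $u_U$.
A site with $v(y)=v_+(y)$ has $v(y)=u_U(y)$ and so has $p_y(v)\le0$, and the other sites of $U$ have $p_y(v)\le0$ by construction.
Thus $v$ stabilizes $U$, and $v\ge u_U$.

\subsubsection*{The limit profile}

Let $g(t)$ equal $1$ if $d=1$, $1+\log_+(1/t)$ if $d=2$, and $t^{2-d}$ if $d\ge3$.

\begin{lemma}\label{lem:profile}
There are $r>0$ and a radial solution of~\eqref{eq:pde} with $w(z)\asymp(r-|z|)_+^4\,g(|z|)$.
Away from the origin $\sqrt w$ is $C^{1,1}$, and $|\nabla^j\sqrt w(z)|\lesssim\sqrt{g(|z|)}\,|z|^{-j}$ for $j=1,2$.
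\end{lemma}

\begin{proof}
Consider the continuous functions on $(0,1)$ that are comparable to $(1-t)^4g(t)$, with the complete metric $\sup|\log(\phi_1/\phi_2)|$.
The map
\[
T\phi(t)=2d\kappa\int_t^1s^{1-d}\int_s^1\tau^{d-1}\sqrt{\phi(\tau)}\dd\tau\dd s
\]
preserves this class.
It is monotone and homogeneous of degree $\frac12$, hence a contraction.
Its fixed point $\phi$, extended by zero, solves~\eqref{eq:pde} with right-hand side $m\delta_0$ for some $0<m<\infty$.
Take $w=r^4\phi(|\cdot|/r)$ with $r^{d+2}m=1$.
The derivative bounds follow from $|\phi'|\lesssim(1-t)^3t^{1-d}$, $|\phi''|\lesssim(1-t)^2t^{-d}$ and $t^{2-d}\le g(t)$.
\end{proof}

From now on $U=\{x\in\Z^d:|x|<(r+1)R\}$, and estimates are for sites in $U$ or adjacent to it.
For $d\ge2$ we set $W(0)=W(e_1)$.
Define
\[
\gamma(x)=R^{2-d}g(\jp x/R),\qquad A=n\gamma,\qquad e(x)=1+\sqrt{A(x)}\,\jp x^{-2}.
\]
Then $G_U(x,y)\lesssim\gamma(x-y)$, $A\gtrsim R^4$ and $W\lesssim A$, with $W\asymp A$ for $|x|\le rR/2$.
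We will often use that
\begin{equation}\label{eq:split}
n\jp x^{-d}\lesssim\begin{cases}A\jp x^{-2}\lesssim e\sqrt W,&|x|\le rR/2,\\ R^2,&|x|\ge rR/4.\end{cases}
\end{equation}

Let $\Gamma$ be the Green function of $\Z^d$ if $d\ge3$, and minus the potential kernel otherwise.
Then $L\Gamma=\delta_0$ and $\Gamma(x)=\Gamma_c(x)+O(|x|^{-d})$, where $\Gamma_c$ is a fundamental solution of $-\frac1{2d}\Delta$~\cite[Chapter~4]{LL}.
Let $\mu(y)$ be the integral of $\kappa R^2\sqrt{w(\cdot/R)}$ over the unit cube centered at $y$, so that $\sum\mu=n$ and $\mu\lesssim\sqrt A$.
The lattice version of the profile is
\[
\bar u=\Gamma*(n\delta_0-\mu),\qquad L\bar u=n\delta_0-\mu .
\]

\begin{lemma}\label{lem:lattice}
We have:
\begin{itemize}
\item[(a)] $|\mu-\kappa\sqrt W|\lesssim e$;
\item[(b)] $|\bar u-W|\lesssim n\jp x^{-d}+\sqrt A\log^2R$;
\item[(c)] $\bar u\gtrsim A$ for $|x|\le rR/2$;
\item[(d)] $G_Ue\prec\sqrt A$ if $d\ge2$, and $G_Ue\lesssim R^3$ if $d=1$.
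\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the midpoint rule, except at $0$, where both terms are $O(e(0))$.
For (b), compare $\bar u$ with the continuum identity $W=n\Gamma_c-\kappa\Gamma_c*\sqrt W$.
The first terms differ by $O(n\jp x^{-d})$.
On the cube centered at $y$, expand $\Gamma_c$ to first order and use that the linear term has mean zero.
That cube then contributes an error
\[
O\Big(\sqrt{A(y)}\,\big(\jp{x-y}^{-d}+\jp{x-y}^{1-d}\jp y^{-1}\big)\Big),
\]
and the sum over $|y|\lesssim R$ is $O(\sqrt{A(x)}\log^2R)$.
At $x=0$, for $d\ge2$, use $\bar u(e_1)=P\bar u(0)=\bar u(0)+O(n)$.
Part (c) follows from (b) outside a ball of fixed radius, and inside it from the minimum principle, as $L\bar u\ge-\mu$.
Part (d) follows by summing $\gamma(x-y)e(y)$ over $y$.
\end{proof}

Let $H=R^{4-d/2}$ for $d\le3$, and $H=\sqrt{n\Gamma}$ for $d\ge4$.
Then $LH\ge0$ and $\sqrt A\lesssim H\lesssim R^{-1/2}A$.
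The following estimate is proved in \S\ref{sec:shape}.

\begin{proposition}\label{prop:apriori}
For every $d$, we have $u_U-\bar u\prec H$ on $U$, and $u_n=u_U$ w.o.p.
\end{proposition}

\section{Single-block estimate}\label{sec:block}

In \S\S\ref{sec:block}--\ref{sec:edge} we take $d\le3$, and write $u=u_U$ and $h=R^{4-d/2}$.
Let $\eta=n^\eps h$, where $0<\eps<\frac1{100}$ will be chosen later.
On $U$ define
\[
v_-=\lfloor\bar u-\eta\rfloor_+,\qquad v_+=\lfloor\bar u+\eta\rfloor,\qquad V=\frac{\kappa}{2\sqrt{W+\eta}} ,
\]
and set $v_\pm=0$ outside $U$.
By Proposition~\ref{prop:apriori}, $v_-\le u\le v_+$ w.o.p.
For $y\ne0$ we have $P\bar u=\bar u+\mu$, so $|Pv_--W|\lesssim\eta+n\jp y^{-d}$.
With~\eqref{eq:mean}, \eqref{eq:split} and Lemma~\ref{lem:lattice}(a), this gives
\begin{equation}\label{eq:mlow}
|m_y(v_-)-\mu(y)|\lesssim\eta V(y)+e(y).
\end{equation}
The bound also holds at $y=0$, where both terms are $O(e(0))$.

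Let $s_y=\pm1$ be the sign of $D_y(v_-)$, equal to $1$ in case of a tie.
For $v\ge v_-$ put $\Lambda_y(v)=|D_y(v)|-s_yD_y(v)\ge0$, which vanishes unless the imbalance has changed sign.
Then
\begin{equation}\label{eq:decomp}
|D_y(v)|=|D_y(v_-)|+s_y\big(D_y(v)-D_y(v_-)\big)+\Lambda_y(v).
\end{equation}
For deterministic $v$ the middle term is centered, so $\E\Lambda_y(v)=2m_y(v)-2m_y(v_-)$.
Our aim is to use this identity for $v=u$, which is not deterministic.

Partition $\Z^d$ into cubes of side $\ell=\lfloor\sqrt R\rfloor$.
Their intersections with $U$ are the \emph{blocks}, and $B^+$ denotes a block $B$ together with its neighbors.
Let $b=R^{15/16}$, and call $B$ \emph{regular} if it lies in $\{b\le|y|\le rR-b\}$.
Within distance $b/2$ of a regular block,
\begin{equation}\label{eq:regular}
W\gtrsim R^{15/4},\qquad A\prec R^{65/16},\qquad \bar u-W\prec R^{35/16}\le hR^{-5/16}.
\end{equation}
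For an integer $|j|\le\eta/2$, the odometer $v^j=\lfloor W+j\rfloor$ on $B^+$ therefore lies between $v_-$ and $v_+$.
Moreover $Pv^j=W+j+O(hR^{-1/4})$ on $B$.
Expanding the square root in~\eqref{eq:mean},
\begin{equation}\label{eq:mlin}
m_y(v^j)=\mu(y)+jV(y)+O\big(n^\eps\eta R^{-1/4}V(y)+e(y)\big),\qquad y\in B.
\end{equation}

\begin{proposition}\label{prop:block}
Fix a block $B$, deterministic weights $K:B\to[0,\infty)$ and $\beta\in(0,1]$.
Let
\[
\cE_B(\beta)=n^{3\eps}\Big(\beta\eta\sum_BKV+\beta^{-1}\sqrt\eta\,\max_BK\Big).
\]
W.o.p., every odometer $v$ with $v_-\le v\le v_+$ satisfies the following.
\begin{itemize}
\item[(i)] $\sum_{y\in B}K(y)\Lambda_y(v)\le\cE_B(1)$.
\item[(ii)] If $B$ is regular and $|v-v^j|\le\beta^2\eta$ on $B^+$ for some integer $|j|\le\eta/2$, then
\[
\Big|\sum_{y\in B}K(y)\big(\Lambda_y(v)-2m_y(v^j)+2m_y(v_-)\big)\Big|\le\cE_B(\beta).
\]
\end{itemize}
\end{proposition}

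\begin{proof}
We may assume $\max K=1$.
Let $J=n^\eps\sqrt\eta$, and let $X_y$ be the indicator of $\{|D_y(v_-)|\le J\}$.
By~\eqref{eq:modulus}, w.o.p.\ $|D_y(v)-D_y(v_-)|\le J$ for all $v$ under consideration.
So the sign at $y$ can change only if $X_y=1$.
Using~\eqref{eq:modulus} again in case (ii), w.o.p.
\begin{equation}\label{eq:sparse}
\Lambda_y(v)\le2JX_y,\qquad|\Lambda_y(v)-\Lambda_y(v^j)|\le2\beta JX_y .
\end{equation}

Next, $\E X_y\lesssim JV(y)$.
This is trivial if $W(y)\le4\eta$.
Otherwise $Pv_-(y)\gtrsim W(y)$ by Lemma~\ref{lem:lattice}(b,c), and it follows from~\eqref{eq:mean}.

Put $X^j_y=\min\{\Lambda_y(v^j)/2J,\,X_y\}$.
This variable lies in $[0,1]$ and depends only on the stacks at the neighbors of $y$.
Sites that are congruent modulo $3$ thus give independent variables.
Apply H\"older's inequality to the $3^d$ classes, and use $\E e^{t(X^j_y-\E X^j_y)}\le e^{Ct^2\E X_y}$ for $|t|\le3^d$.
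Summing over all possible values of $j$, we get
\[
\sum_{|j|\le\eta/2}\E\exp\Big(\pm\beta\sum_{y\in B}K(y)(X^j_y-\E X^j_y)\Big)\le(\eta+1)\exp\Big(C\beta^2J\sum_BKV\Big).
\]
By Markov's inequality, w.o.p.\ all $j$ satisfy
\begin{equation}\label{eq:allj}
\Big|\sum_{y\in B}K(y)(X^j_y-\E X^j_y)\Big|\le C\beta J\sum_BKV+\beta^{-1}n^\eps .
\end{equation}
The same argument for $X_y$, with $\beta=1$, gives $\sum_BKX\lesssim J\sum_BKV+n^\eps$ w.o.p.
With~\eqref{eq:sparse}, this proves (i).
It also shows that replacing $v$ by $v^j$ in (ii) costs $o(\cE_B(\beta))$.

Finally, $2JX^j_y=\Lambda_y(v^j)$ w.o.p.
Both sides are polynomially bounded, so their means differ by $O(n^{-k})$ for every $k$.
Multiplying~\eqref{eq:allj} by $2J$ proves (ii).
\end{proof}

\section{Proof of Gaussian fluctuations}\label{sec:clt}

Let $Y=u-\bar u$ and $\xi_y=\frac12|D_y(v_-)|-m_y(v_-)$.
We show that $Y$ is close to a linear function of $\xi$.

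\subsubsection*{Mass balance and coarse-grained odometers}

The mass balance equations force $Y$ to be almost constant on a block.

\begin{lemma}\label{lem:osc}
W.o.p., for each regular block $B$ there is an integer $|j_B|\le\eta/2$ such that $|Y-j_B|+|u-v^{j_B}|\le\eta R^{-1/16}$ on $B^+$.
\end{lemma}

\begin{proof}
Let $B'$ be the ball of radius $\rho=R^{7/12}$ around a point $z\in B$.
By~\eqref{eq:balance}, \eqref{eq:modulus} and~\eqref{eq:mlow},
\[
LY=\mu+N(u)-\tfrac12|D(u)|=N(v_-)-\xi+O_\prec(\sqrt\eta)\quad\text{on }B'.
\]
Write $Y$ on $B'$ as $G_{B'}LY$ plus a harmonic function.
The latter is bounded by $\eta$ w.o.p.
By the difference estimate for harmonic functions~\cite[\S6.3]{LL}, its oscillation on $B^+$ is $O(\eta\ell/\rho)$.

The sum $G_{B'}(N(v_-)-\xi)(x)$ is centered, and changing one instruction at $y$ changes it by $O(\sum_{y'\sim y}G_{B'}(x,y'))$.
We apply~\eqref{eq:azuma} to its Doob martingale, and use $\sum_yG_{B'}(x,y)^2\lesssim\rho^{4-d}$ and~\eqref{eq:regular}.
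This gives
\[
G_{B'}LY\prec R^{65/32}\rho^{2-d/2}+\rho^2\sqrt\eta\lesssim\eta R^{-1/12}.
\]
So the oscillation of $Y$ on $B^+$ is $O_\prec(\eta R^{-1/12})$.
Take $j_B=\lfloor Y(z)\rfloor\prec h$, and use~\eqref{eq:regular}.
\end{proof}

\subsubsection*{The killed walk}

Let $K(x,y)$ be the Green function of $L+V$ in $U$, extended by zero.
Consider the walk killed with probability $V(y)/(1+V(y))$ at each visit to $y$, and on leaving $U$.
Started at $x$, it is killed at $y\in U$ with probability $K(x,y)V(y)$.
Hence
\begin{equation}\label{eq:K}
\begin{gathered}
K\le G_U,\qquad\sum_yK(x,y)V(y)\le1,\\
\sum_{y\sim y'}\big(K(x,y)-K(x,y')\big)^2\lesssim K(x,x),
\end{gathered}
\end{equation}
where the last bound comes from pairing $K(x,\cdot)$ with $(L+V)K(x,\cdot)=\delta_x$.

Call $rR-|y|$ the \emph{depth} of $y$.
Within distance $t/4$ of a site of depth $t\in[b,rR/4]$ we have $V\gtrsim t^{-2}$.
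So, with probability bounded below, the walk from that site is killed within $t^2$ steps and before moving by $t/4$.
Applying this at dyadic depths, we find $c>0$, independent of $\eps$, such that for $b\le s\le t$
\begin{equation}\label{eq:kill}
\Pb\big(\text{the walk from depth $t$ reaches depth at most $s$ alive}\big)\lesssim(s/t)^c .
\end{equation}

\subsubsection*{Linearizing the odometer}

\begin{proposition}\label{prop:linear}
For $\eps$ small enough there is $\alpha>0$ with the following property.
Fix $c_0>0$.
Uniformly over sites $x$ of depth at least $R^{31/32}$, with $|x|\ge c_0R$ if $d\ge2$, w.o.p.
\[
\Big|u_n(x)-W(x)+\sum_yK(x,y)\xi_y\Big|\le hR^{-\alpha}.
\]
\end{proposition}

\begin{proof}
Write $K(y)=K(x,y)$.
By Lemma~\ref{lem:lattice}, the quantities $|\bar u-W|(x)$, $G_Ue(x)$ and $\max_{\partial U}|Y|$ are all $O_\prec(hR^{-1/2})$.
Thus
\[
u(x)-W(x)=\sum_yK(y)(L+V)Y(y)+O_\prec(hR^{-1/2}).
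\]
By~\eqref{eq:balance} and~\eqref{eq:decomp}, w.o.p.
\begin{gather*}
(L+V)Y(y)=-\xi_y+N_y(u)-\tfrac12s_y\big(D_y(u)-D_y(v_-)\big)+\Theta_y,\\
\Theta_y=\mu(y)-m_y(v_-)-\tfrac12\Lambda_y(u)+V(y)Y(y).
\end{gather*}
We bound the sums against $K$ of the last three terms.
For the first two we use the restarted exploration, which ends at $u$ w.o.p.

The martingale $\sum_yK(y)N_y(v_t)$ changes by $O(\max_{y\sim z}|K(y)-K(z)|)$ when $z$ fires, and $z$ fires $O(A(z))$ times.
For $|z|\ge b$ we use $A\prec R^{65/16}$ and the last bound in~\eqref{eq:K}.
For $|z|<b$ we use $K\lesssim R^{2-d}$ and $\sum_{|z|<b}A\lesssim R^{3+d}b$.
The sum in~\eqref{eq:azuma} is then $O(h^2R^{-1/16})$, so $\sum_yK(y)N_y(u)\prec hR^{-1/32}$.

Once the odometer $v_-$ is reached, the signs $s_y$ are known, and each site fires $O(\eta)$ more times.
As $\sum_yK(y)^2\lesssim R^{4-d}$, \eqref{eq:azuma} gives
\[
\sum_yK(y)s_y\big(D_y(u)-D_y(v_-)\big)\prec(\eta R^{4-d})^{1/2}\le\eta R^{-1/4}.
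\]

For $\Theta$ we sum over blocks.
Since $K(y)\lesssim\gamma(x-y)$,
\begin{equation}\label{eq:maxK}
\sqrt\eta\sum_B\max_BK\lesssim\sqrt\eta\,\big(R^2\ell^{-d}+\gamma(0)\big)\lesssim\eta R^{-1/4}.
\end{equation}
On a regular block, Lemma~\ref{lem:osc} lets us apply Proposition~\ref{prop:block}(ii) with $v=u$, $j=j_B$ and $\beta=R^{-1/32}$.
Up to an error $\cE_B(\beta)$, this replaces $\Theta_y$ by $\mu(y)-m_y(v^{j_B})+V(y)Y(y)$.
By~\eqref{eq:mlin} and Lemma~\ref{lem:osc}, this last quantity is $O(n^\eps\eta R^{-1/16}V(y)+e(y))$.
Using~\eqref{eq:K} and~\eqref{eq:maxK}, the regular blocks contribute $O(n^{3\eps}\eta R^{-1/32})$ in total, w.o.p.

On any other block, \eqref{eq:mlow} and Proposition~\ref{prop:block}(i) give
\[
\Big|\sum_BK\Theta\Big|\lesssim\cE_B(1)+\sum_BKe .
\]
The sites of these blocks have $|y|\le2b$ or depth at most $2b$.
The sum of $KV$ over the first kind is $O((b/R)^d)$, because there $K\lesssim R^{2-d}$ and $V\lesssim R^{-2}$.
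Over the second kind it is $O(R^{-c/32})$, by~\eqref{eq:kill}.

Altogether the error is $O_\prec(n^{4\eps}hR^{-c'})$ with $c'>0$ independent of $\eps$.
Choose $\eps$ small, and recall that $u_n=u$ w.o.p.
\end{proof}

\subsubsection*{Computing the variance}

Suppose $x/R\to z$ with $|z|<r$.
Inside the ball of radius $r$, the function $R^2V(R\,\cdot)$ tends to $\kappa/(2\sqrt w)$ locally uniformly.
Apply Donsker's theorem up to depth $sR$, and then let $s\to0$ using~\eqref{eq:kill}.
This shows that $R^{d-2}K(x,R\,\cdot)$ tends weakly to $\cK(z,\cdot)$ inside the ball.
On compact subsets of the ball which avoid $z$ we have $K\lesssim R^{2-d}$ and $|LK|\lesssim R^{-d}$.
By the interior gradient estimate, the convergence is uniform on such sets.
For $d=1$ there is no need to avoid $z$, since $\sum_{U}|LK(x,\cdot)|\le2$.

Now suppose $y/R\to z'$ with $0<|z'|<r$.
Near $y$, the field $R^{-2}D(v_-)$ converges, with all moments, to a Gaussian field of variance $\frac{2d-1}{d}w(z')$.
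Two distinct sites have correlation $-\varrho$ times their number of common neighbors.
There are $2d$ sites sharing one neighbor with $y$, and $2d(d-1)$ sharing two.
Absolute values of standard Gaussians with correlation $\pm t$ have covariance $\chi(t)$.
Therefore
\begin{equation}\label{eq:cov}
R^{-4}\sum_{y'}\operatorname{Cov}(\xi_y,\xi_{y'})\to\sigma_d^2\,w(z').
\end{equation}

Let $S_i=h^{-1}\sum_yK(x_i,y)\xi_y$.
We have $\|\xi_y\|_3\lesssim\sqrt{Pv_-(y)}\lesssim\sqrt{A(y)}$, and $\xi_y=0$ for $|y|>rR+1$.
The function $g(|z_i-\cdot|)\,g(|z_j-\cdot|)\,g(|\cdot|)$ is locally integrable, as $d\le3$.
By dominated convergence, $\E S_iS_j$ tends to the covariance in Theorem~\ref{thm:clt}.

A sum of centered variables with a dependency graph of bounded degree is asymptotically Gaussian if its variance converges and the sum of the third absolute moments tends to zero~\cite{CS}.
Here that sum is at most $Ch^{-3}\sum_y\gamma(x_i-y)^3A(y)^{3/2}\lesssim R^{-d/2}\log R$.
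So every linear combination of the $S_i$ is asymptotically Gaussian.
By Proposition~\ref{prop:linear} and~\eqref{eq:total}, $h^{-1}(u_n(x_i)-W(x_i))+S_i\to0$ in $L^2$.
This proves Theorem~\ref{thm:clt}.

For $d=1$ the operator is $-\frac12\partial^2+3(r-|y|)^{-2}$.
Solving it, for $z\ge0$ and $y\le z$,
\begin{equation}\label{eq:explicit}
\cK(z,y)=\frac{(r-z)^3\psi(y)}{3r^5},\qquad
\psi(y)=\begin{cases}(r+y)^3,&y\le0,\\ \frac15\big(6r^5(r-y)^{-2}-(r-y)^3\big),&y\ge0.\end{cases}
\end{equation}
In particular $\int\cK(0,y)^2w(y)\dd y=r^4/198$.

\section{The rightmost particle}\label{sec:edge}

Let $d=1$, $a=1/(72\pi)$ and $t_y=rR-y$, so that $W(y)=at_y^4$ for $0\le y\le rR$.
Fix $x=\lfloor rR-R^{1-\lambda}\rfloor$, where $0<\lambda<\min\{\frac1{32},\frac\alpha3,\frac c{96}\}$.

\subsubsection*{Reduction to the odometer at one site}

For a site $z$ and an integer $m$, let $v_{z,m}$ be the least odometer on $[z,\infty)$ that equals $m$ at $z$ and stabilizes $(z,\infty)$, with no initial particles there.
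It is non-decreasing in $m$.
If the source is at $z$ or to its left, the final odometer $u'$ agrees with $v_{z,u'(z)}$ on $[z,\infty)$.
Indeed $u'\ge v_{z,u'(z)}$, and substituting the latter for $u'$ on $(z,\infty)$ still stabilizes $\Z$.

Let $m=as^4$ with $R^{1/4}/3\le s\le R$, let $|z|\le2rR$, and let $\eps'>0$ be small.
Using the same stacks, consider sources of $n_\pm$ pairs at $z$, where $rn_\pm^{1/3}=s\pm s^{1/2+\eps'}+O(1)$.
By Theorem~\ref{thm:shape}, w.o.p.\ their odometers $u_\pm$ satisfy $u_-(z)\le m\le u_+(z)$.
Then $u_-\le v_{z,m}\le u_+$ on $[z,\infty)$.
Applying Theorem~\ref{thm:shape} again, w.o.p.\ for all such $z$ and $m$ the function $v_{z,m}$ vanishes beyond $z+2s$, and
\[
z'+\big(v_{z,m}(z')/a\big)^{1/4}=z+s+O(s^{1/2+\eps'}),\qquad z'=z+\lfloor s/2\rfloor .
\]

Start with $z=x$ and $m=u_n(x)$, for which $s\sim t_x$.
Repeat the step $z\mapsto z'$, which roughly halves $s$, until $s\le R^{1/4}$.
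The quantity $z+s$ changes by $O_\prec(t_x^{1/2})$ in total, and at the end $\rho_n\le z+2s+1$.

We also have $\rho_n>z$ w.o.p.
Otherwise the net flow of oil through every edge to the right of $z$ would be zero.
By~\eqref{eq:modulus}, $\sqrt{u_n}$ would then change by $O_\prec(1)$ across each such edge, and could not fall from $\sqrt a\,s^2$ to $0$ within $2s+1$ steps.

Hence $\rho_n=x+(u_n(x)/a)^{1/4}+O_\prec(t_x^{1/2})$.
We expand the fourth root, with error $O_\prec(h^2t_x^{-7})$, and apply Proposition~\ref{prop:linear}.
By the choice of $\lambda$, w.o.p.
\begin{equation}\label{eq:edge}
\rho_n=rR-\sum_y\frac{K(x,y)}{4at_x^3}\,\xi_y+o(\sqrt R).
\end{equation}

\subsubsection*{The Green function near the boundary}

Let $\phi$ be a positive solution of $(L+V)\phi=0$ in $U$ which vanishes just to the right of $U$.
It is decreasing, and $K(\cdot,y)$ is proportional to $\phi$ on $[y,\infty)\cap U$.
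We claim that
\begin{equation}\label{eq:ratio}
\phi(x)/\phi(y)=(1+o(1))(t_x/t_y)^3\quad\text{uniformly in }0\le y\le x.
\end{equation}
Between $0$ and $y_b=\lfloor rR-b\rfloor$ we have $Vt^2=3+O(R^{-1/5})$.
So, for $\iota=R^{-1/10}$,
\[
(L+V)\,t^{3+\iota}\le0\le(L+V)\,t^{3-\iota}.
\]
The maximum principle on $[y,y_b]$ gives
\[
(t_x/t_y)^{3+\iota}-q\le\phi(x)/\phi(y)\le(t_x/t_y)^{3-\iota}+q,
\]
where $q$ is the probability that the killed walk from $x$ reaches $y_b$.
By~\eqref{eq:kill}, $q\lesssim R^{-c/32}=o(R^{-3\lambda})$, and~\eqref{eq:ratio} follows.

Thus $K(x,y)\sim(t_x/t_{y_+})^3K(y_+,y)$ uniformly in $y\le x$, where $y_+=\max(y,0)$.
By~\eqref{eq:explicit} and the convergence of $K$, when $y/R\to y_*\in(-r,r)$ we get
\[
R^2K(x,y)/(4at_x^3)\to\psi(y_*)/(3r^2).
\]
For $0\le y\le x$ we have $K(y,y)\lesssim t_y$.
Indeed, in $t_y^2$ steps the walk makes $O(t_y)$ visits to $y$ on average, and is killed with probability bounded below.
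Also $v_-\le W$, so $\|\xi_y\|_3\lesssim1+\sqrt{W(y)}$.
For $y>x$ we use $K(x,y)\le K(x,x)$.
It follows that the sum in~\eqref{eq:edge} has $O(R)$ terms, each bounded in $L^3$, and that only $o(R)$ nonzero terms have $y>x$.

As in \S\ref{sec:clt}, this sum divided by $\sqrt R=n^{1/6}$ is asymptotically Gaussian.
By~\eqref{eq:cov} its limiting variance is
\[
\frac{\sigma_1^2}{9r^4}\int_{-r}^r\psi^2w=\frac{\sigma_1^2}{9r^4}\cdot\frac{16\,ar^{11}}{11}=\frac4{99}\sigma_1^2r^4,
\]
since $ar^3=\frac14$.
This proves Theorem~\ref{thm:edge}.

\section{Limit shape}\label{sec:shape}

Here $d\ge1$, and $\eps>0$ is small but otherwise arbitrary.
We prove Proposition~\ref{prop:apriori} and Theorem~\ref{thm:shape}.
Let $f=\E u_U$.

\subsubsection*{Concentration}

The next lemma is a local form of the observation in~\cite{CGHL} that the number of pairs is a supermartingale.
A comparison with the Green function also underlies~\cite{CST}.

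\begin{lemma}\label{lem:green}
Let $\Psi_x(\omega)$ be the mean odometer at $x$ when a finite configuration $\omega$ is stabilized in $U$.
If $\omega$ has $p(y)$ pairs at each $y$, then $\Psi_x(\omega)\le G_Up(x)$.
Adding one particle at $y$ increases $\Psi_x$ by an amount in $[0,G_U(x,y)]$.
\end{lemma}

\begin{proof}
Along a legal exploration the number of pairs at a site stays non-negative, and the absolute value of its imbalance is a submartingale.
The analogue of~\eqref{eq:pairs} for $\omega$ thus gives $L\E v_t\le p$ on $U$, which proves the first claim.
For the second, stabilize $\omega$ before adding the particle.
The addition creates at most one pair in $U$, and the first claim applies to the unused instructions.
\end{proof}

In particular $f\lesssim A$.
Fire legally in $U$, but stop if some site $y$ has fired $n^\eps A(y)$ times.
Let $\omega_t$ be the configuration after $t$ steps.
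The Doob martingale of $u_U(x)$ is $M^x_t=v_t(x)+\Psi_x(\omega_t)$.
When $y$ fires, the possible outcomes differ only in the positions of two particles next to $y$.
By Lemma~\ref{lem:green}, $M^x$ changes by $O(\gamma(x-y))$.
Summation shows that
\[
\sum_{y\in U}A(y)\gamma(x-y)^2\lesssim H(x)^2\log R .
\]
By~\eqref{eq:azuma}, w.o.p.\ $|M^x_t-f(x)|\le n^\eps H(x)$ for all $x$ and $t$.
On this event $v_t(x)\le M^x_t<n^\eps A(x)$, so the exploration is not interrupted.
Therefore
\begin{equation}\label{eq:conc}
u_U-f\prec H .
\end{equation}

\subsubsection*{The mean odometer}

By~\eqref{eq:balance} and~\eqref{eq:mart}, on $U$ we have $Lf=n\delta_0-\nu$, where
\[
\nu(x)=\tfrac12\E|D_x(u_U)|\lesssim\sqrt{Pf(x)}\lesssim\sqrt{A(x)} .
\]
Let $\eta=n^\eps H$, and now take $v_-=\lfloor f-\eta\rfloor_+$ and $v_+=\lfloor f+\eta\rfloor$ on $U$.
Run the restarted exploration, and then continue firing until the odometer is $v_+$.
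The process $|D_x|$ is a polynomially bounded submartingale.
By~\eqref{eq:conc}, the restarted exploration ends at $u_U$ w.o.p.
Hence
\[
m_x(v_-)-1\le\nu(x)\le m_x(v_+)+1 .
\]
Using~\eqref{eq:mean}, $P\eta\le\eta$, and $Pf=f+O(H)$ away from the origin, we obtain
\[
\kappa\sqrt{(f-2\eta)_+}-Ce\le\nu\le\kappa\sqrt{f+2\eta}+Ce\quad\text{on }U.
\]
At the origin this holds because all terms are $O(e(0))$.
By Lemma~\ref{lem:lattice}(a,b) and~\eqref{eq:split}, there is a constant $C_1$ such that
\[
f\ge\bar u+3\eta\ \Rightarrow\ \nu\ge\mu-C_1e,\qquad f\le\bar u-3\eta\ \Rightarrow\ \nu\le\mu+C_1e .
\]

Consider $\varphi=\pm(f-\bar u)-3\eta-2C_1G_Ue$, which is negative on $\partial U$.
At a positive maximum in $U$ we would have $0\le L\varphi\le\pm(\mu-\nu)-2C_1e<0$.
So $\varphi\le0$, and $f-\bar u\prec H$ by Lemma~\ref{lem:lattice}(d).
With~\eqref{eq:conc} we get $u_U-\bar u\prec H$.

\subsubsection*{The outer bound}

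We now know that $u_U\prec R^{4-\theta}$ on $\{|x|\ge rR-1\}$.
Let $J=n^\eps R^{2-\theta/2}$.
Fire legally in $U$, but stop if $|D_x|\ge J$ at some site with $|x|\ge rR$.
By~\eqref{eq:modulus}, w.o.p.\ this does not happen.

Let $v$ be the final odometer of this exploration, and $F=\E v\le f$.
Take $|x|\ge rR$.
Since $|D_x(v)|\le J+1$ and $p_x(v)\ge0$, \eqref{eq:mart} and~\eqref{eq:pairs} give
\[
PF(x)\le\E D_x(v)^2\le(J+1)\,\E|D_x(v)|\le2(J+1)\big(PF(x)-F(x)\big).
\]
That is, $F\le(1-\frac1{2J+2})PF$ outside the ball of radius $rR$.
Iterating along a simple random walk,
\[
F(x)\le\max f\cdot\E_x\big[(1-\tfrac1{2J+2})^T\big],
\]
where $T$ is the hitting time of that ball.
If $|x|\ge rR+n^\eps\sqrt J$, then $T>n^\eps J$ w.o.p., so $F(x)=O(n^{-k})$ for every $k$.
Hence, w.o.p., no such site fires.

As $n^\eps\sqrt J=n^{3\eps/2}R^{1-\theta/4}=o(R)$, no particle leaves $U$, and so $u_n=u_U$ w.o.p.
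This completes the proof of Proposition~\ref{prop:apriori}, and gives the outer inclusion in Theorem~\ref{thm:shape}.
The odometer estimate in that theorem follows from Lemma~\ref{lem:lattice}(b).
The inner inclusion follows from Lemma~\ref{lem:lattice}(c) for $|x|\le rR/2$, and from $W\gtrsim(rR-|x|)^4$ for the other sites.

\begin{thebibliography}{99}

\bibitem{ARS} A.~Asselah, L.~T.~Rolla and B.~Schapira.
Diffusive bounds for the critical density of activated random walks.
arXiv:1907.12694.

\bibitem{BGH} R.~Basu, S.~Ganguly and C.~Hoffman.
Non-fixation for conservative stochastic dynamics on the line.
\emph{Comm. Math. Phys.} 358 (2018).

\bibitem{BL} B.~Bond and L.~Levine.
Abelian networks I. Foundations and examples.
\emph{SIAM J. Discrete Math.} 30 (2016).

\bibitem{CGHL} E.~Candellero, S.~Ganguly, C.~Hoffman and L.~Levine.
Oil and water: a two-type internal aggregation model.
\emph{Ann. Probab.} 45 (2017).

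\bibitem{CST} E.~Candellero, A.~Stauffer and L.~Taggi.
Abelian oil and water dynamics does not have an absorbing-state phase transition.
\emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem{CS} L.~H.~Y.~Chen and Q.-M.~Shao.
Normal approximation under local dependence.
\emph{Ann. Probab.} 32 (2004).

\bibitem{EKY} L.~Erd\H{o}s, A.~Knowles and H.-T.~Yau.
Averaging fluctuations in resolvents of random band matrices.
\emph{Ann. Henri Poincar\'e} 14 (2013).

\bibitem{JLS} D.~Jerison, L.~Levine and S.~Sheffield.
Internal DLA and the Gaussian free field.
\emph{Duke Math. J.} 163 (2014).

\bibitem{LBG} G.~F.~Lawler, M.~Bramson and D.~Griffeath.
Internal diffusion limited aggregation.
\emph{Ann. Probab.} 20 (1992).

\bibitem{LL} G.~F.~Lawler and V.~Limic.
\emph{Random Walk: A Modern Introduction}.
Cambridge University Press, 2010.

\end{thebibliography}

\end{document}
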